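\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Fav}{\mathrm{Fav}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\title{Projections of sets with small analytic capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E\subset\C$ be compact and let $\varepsilon>0$. Assume that $E$ is removable for analytic functions which grow no faster than $(\log 1/\dist(z,E))^{\varepsilon}$. We prove that there is a null set of lines which contains almost every line through every point of $E$. In particular, every measure on $E$ has singular projections in almost every direction. Nothing is assumed about the length, density or regularity of $E$. For $\varepsilon=0$ the statement would be a version for measures of the open half of Vitushkin's conjecture. We prove this endpoint for sets of directions with finite entropy.
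\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E\subset\R^2=\C$ be compact, and write $\pi_\theta(x)=\operatorname{Re}(e^{-i\theta}x)$. The Favard length and the analytic capacity of $E$ are
\[
\Fav(E)=\int_0^\pi \mathcal H^1(\pi_\theta(E))\,d\theta
\quad\text{and}\quad
\gamma(E)=\sup_f |f'(\infty)|.
\]
The supremum runs over analytic functions $f\colon\C\setminus E\to\C$ with $|f|\le1$, and $f'(\infty)=\lim_{z\to\infty}z(f(z)-f(\infty))$. One has $\gamma(E)=0$ exactly when $E$ is removable for bounded analytic functions. Vitushkin \cite{Vit} conjectured that $\gamma(E)=0$ if and only if $\Fav(E)=0$. For sets of finite length this is true, by the Besicovitch projection theorem \cite{Bes} and the theorems of Calder\'on \cite{Cal} and David \cite{Dav}. In general it is false \cite{Mat}, and there are sets with $\Fav(E)=0<\gamma(E)$ \cite{JM}. The implication
\begin{equation}\label{conj}
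\gamma(E)=0\quad\Longrightarrow\quad\Fav(E)=0
\end{equation}
remains open, see \cite{CDD,TolSurvey}.

The usual way from projections to capacity passes through Lipschitz graphs. It works when the Favard length is nearly maximal, by a theorem of Chang, D\k{a}browski, Orponen and Villa \cite{CDOV}, and for Ahlfors regular sets, by a theorem of D\k{a}browski \cite{Dab2}. But the grid example in \cite[Section 6]{CDOV} shows that large projections need not produce large pieces of graphs, and a set of non-$\sigma$-finite length may have no rectifiable part to work with.

In Theorem \ref{main} we obtain a projection theorem for arbitrary compact sets, at the price of allowing the analytic functions a very slow growth. Let $\ell_{x,\theta}=\pi_\theta^{-1}\{\pi_\theta(x)\}$, and let $\eta$ be the usual measure on lines (see Section \ref{s:prelim}).

\begin{thm}\label{main}
Let $E\subset\C$ be compact and let $\varepsilon>0$. Assume that every analytic function $f\colon\C\setminus E\to\C$ satisfying
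\begin{equation}\label{growth}
|f(z)|\le \Big[\log\Big(e+\frac1{\dist(z,E)}\Big)\Big]^{\varepsilon},\qquad z\in\C\setminus E,
\end{equation}
is constant. Then there is a Borel set of lines $\cZ$ with $\eta(\cZ)=0$ such that for every $x\in E$,
\begin{equation}\label{concl}
\ell_{x,\theta}\in\cZ\quad\text{for almost every }\theta\in[0,\pi).
\end{equation}
\end{thm}

We write $E(\delta)$ for the closed $\delta$-neighbourhood of $E$.

\begin{cor}\label{cor1}
Let $\mu$ be a finite Borel measure with compact support $E\subset\C$. Assume that $\pi_\theta\mu$ has a non-zero absolutely continuous part for all $\theta$ in a set of positive measure. Then, for every $\varepsilon>0$, there is a non-constant analytic function on $\C\setminus E$ satisfying \eqref{growth}, and
\begin{equation}\label{decay}
\lim_{\delta\to0}\ \gamma(E(\delta))\,(\log 1/\delta)^{\varepsilon}=\infty .
\end{equation}
\end{cor}

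For comparison, Frostman's lemma and the standard estimate for curvature give $\gamma(E(\delta))\gtrsim_E(\log1/\delta)^{-1/2}$ whenever $\mathcal H^1(E)>0$. Every rate $(\log 1/\delta)^{-a}$ with $0<a\le\frac12$ is attained by a Cantor set \cite{MTV}, which has non-$\sigma$-finite length if $a<\frac12$. Corollary \ref{cor1} says that non-singular projections rule out all of these rates.

At the endpoint $\varepsilon=0$ we need some regularity of the sets of directions. A closed set $K\subset\R/\pi\mathbb Z$ has \emph{finite entropy} if its complementary arcs $I$ satisfy $\sum_I|I|\log(1/|I|)<\infty$. Intervals have finite entropy, and so do many nowhere dense sets of positive measure.

\begin{thm}\label{endpoint}
Let $E\subset\C$ be compact with $\gamma(E)=0$. Then there is a Borel function $\Lambda\ge0$ on the set of lines such that $\eta(\{\Lambda>t\})\lesssim1/t$ for $t>0$, and
\[
\int_K\log\big(1+\Lambda(\ell_{x,\theta})\big)\,d\theta=\infty
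\]
for every $x\in E$ and every set $K$ of finite entropy and positive measure.
\end{thm}

For a measure $\mu$, let $\rho_\theta(t)=\limsup_{r\to0}\pi_\theta\mu([t-r,t+r])/(2r)\in[0,\infty]$.

\begin{cor}\label{cor2}
Let $\mu$ be a finite Borel measure with compact support $E\subset\C$. Assume that for every $x$ in a set of positive $\mu$ measure there is a set $K_x$ of finite entropy and positive measure with
\[
\int_{K_x}\log\big(1+\rho_\theta(\pi_\theta(x))\big)\,d\theta<\infty .
\]
Then $\gamma(E)>0$.
\end{cor}

We stress that \eqref{conj} itself is not proved here. Theorem \ref{main} falls short of it in two ways. It needs $\varepsilon>0$, and it concerns almost every line through each point of $E$, whereas $\Fav(E)=0$ concerns all of them. The second difference disappears for sets of finite length, but in general it is real, as we show in Section \ref{s:nikodym}.

The closest earlier result is due to Chang and Tolsa \cite{CT}. They proved a lower bound for $\gamma(\spt\mu)$ which is positive if $\int_I\|\pi_\theta\mu\|_{L^2}^2\,d\theta<\infty$ for some interval $I$. Corollary \ref{cor2} contains this qualitative statement. Corollary \ref{cor1} drops both the integrability and the interval, with a loss smaller than any power of $\log(1/\delta)$. Measurable sets of directions were treated in \cite{Dab1,Dab2} for Ahlfors regular sets. Sets of infinite length were treated in \cite{DV,Dab2} when the projections are large at all scales and locations. For recent comparisons between $\gamma$ and $\Fav$ on particular Cantor sets, see \cite{CDD,JMMR}.

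Our method is to let the direction be complex. The maps $x\mapsto x+\lambda\bar x$, $|\lambda|\le1$, interpolate between the identity and the orthogonal projections. The corresponding Cauchy integrals are analytic in $\lambda$, and their boundary values are controlled by projections. Jensen's inequality then does the work usually done by a Lipschitz graph. Complex parameters of this kind go back to Calder\'on \cite{Cal}, and complexified directions are familiar from tomography \cite{Nov}. The role of finite entropy for analytic functions of polynomial growth is classical \cite{Car,Khr}. The only deep result we use is Tolsa's description of analytic capacity \cite{Tol}.

\subsection{Outline of the paper}
Section \ref{s:prelim} collects the facts we need on analytic capacity and introduces the complex directions. In Section \ref{s:main} we reduce Theorem \ref{main} and Corollary \ref{cor1} to Propositions \ref{prop1} and \ref{prop2}. The first turns removability into an efficient covering of $E$, and the second turns the covering into a null set of lines. They are proved in Sections \ref{s:prop1} and \ref{s:prop2}. Theorem \ref{endpoint} and Corollary \ref{cor2} are proved in Section \ref{s:endpoint}, and Section \ref{s:nikodym} contains the example.

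\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
Discs $B(x,r)$ are closed, $\D$ is the open unit disc, and $\T=\partial\D$. We identify the direction $\theta\in[0,\pi)$ with the point $e^{2i\theta}\in\T$. We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and $a\sim b$ if $a\lesssim b\lesssim a$. Subscripts indicate other parameters on which $C$ may depend.

Every line is $\pi_\theta^{-1}\{t\}$ for a unique $(\theta,t)\in[0,\pi)\times\R$, and $\eta$ is the measure $d\theta\,dt$. The set of lines meeting $A\subset\C$ is denoted $\cL(A)$. Thus $\Fav(E)=\eta(\cL(E))$ and $\eta(\cL(B(x,r)))=2\pi r$.

The letter $g$ always denotes a complex valued function in $C_c^\infty(\C)$, and $\|g\|$ is its $L^1$ norm. Its Cauchy transform is
\[
\cC g(x)=\int\frac{g(y)}{x-y}\,dy,
\]
where $dy$ is area measure. The Cauchy transform $\cC\mu$ of a measure is defined likewise. We will use Kolmogorov's inequality: if $\mu$ is a finite measure and $\mu(\{|h|\ge t\})\le b/t$ for all $t>0$, then
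\begin{equation}\label{kolm}
\int|h|^{1/2}\,d\mu\lesssim (b\,\|\mu\|)^{1/2},
\end{equation}
where $\|\mu\|$ is the total mass.

\subsection{Analytic capacity}
Recall that $\gamma$ is monotone and translation invariant, that $\gamma(B(x,r))=r$, and that $\gamma(K(\delta))\to\gamma(K)$ as $\delta\to0$ for compact $K$, see \cite[Chapter 1]{TolBook}. The next lemma is a form of Garabedian's duality \cite{Gar}.

\begin{lemma}\label{l:dual}
Let $K\subset\C$ be compact, and let $w\colon\C\setminus K\to[1,\infty)$ be continuous and bounded near $\infty$. Let $\gamma_w(K)$ be the supremum of $|f'(\infty)|$ over analytic functions on $\C\setminus K$ with $|f|\le w$. Then for every $\kappa>0$ there is $g\in C_c^\infty(\C\setminus K)$ with
\[
\cC g=1\text{ on }K\quad\text{and}\quad\int w|g|\le\gamma_w(K)+\kappa .
\]
\end{lemma}

\begin{proof}
Fix $\chi\in C_c^\infty(\C)$ equal to $1$ near $K$. Let $d$ be the distance in $L^1(\C\setminus K,w\,dy)$ from $\bar\partial\chi$ to the subspace $\{\bar\partial\varphi:\varphi\in C_c^\infty(\C\setminus K)\}$. By the Hahn--Banach theorem there is a function $f$ with $|f|\le w$ which annihilates this subspace and satisfies $|\int f\bar\partial\chi|=d$. By Weyl's lemma $f$ is analytic in $\C\setminus K$, and by Stokes' theorem $\int f\bar\partial\chi=-\pi f'(\infty)$. Hence $d\le\pi\gamma_w(K)$. Choose $\varphi$ which nearly attains the distance, and set $g=\pi^{-1}\bar\partial(\chi-\varphi)$. Then $\cC g=\chi-\varphi$, which equals $1$ on $K$.
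\end{proof}

Let $c(x,y,z)$ be four times the area of the triangle $xyz$ divided by the product of its side lengths, and let $c^2(\mu)=\iiint c(x,y,z)^2\,d\mu(x)\,d\mu(y)\,d\mu(z)$ be Melnikov's curvature of $\mu$.

\begin{thm}[Tolsa \cite{Tol}, see also {\cite[Chapters 4 and 6]{TolBook}}]\label{t:tolsa}
For compact $K\subset\C$, the capacity $\gamma(K)$ is comparable, with absolute constants, to the supremum of $\mu(K)$ over positive measures $\mu$ on $K$ in either of the following classes:
\begin{enumerate}
\item[(i)] $|\cC\mu|\le1$ almost everywhere in $\C$;
\item[(ii)] $\mu(B(x,r))\le r$ for all $x\in\C$ and $r>0$, and $c^2(\mu)\le\mu(K)$.
\end{enumerate}
Moreover, $\gamma(K_1\cup K_2)\lesssim\gamma(K_1)+\gamma(K_2)$ for compact $K_1,K_2$.
\end{thm}

For $\lambda\in\D$, define the real linear map
\[
L_\lambda(x)=x+\lambda\bar x .
\]
Its singular values are $1\pm|\lambda|$. We record three standard consequences of Theorem \ref{t:tolsa}.

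\begin{lemma}\label{l:cap}
Let $K\subset\C$ be compact, $\lambda\in\D$, $g\in C_c^\infty(\C)$ and $a>0$.
\begin{enumerate}
\item[(a)] There is a measure $\mu$ on $K$ such that $\mu(K)\gtrsim\gamma(K)$ and $\mu(S)\lesssim\gamma(S)$ for all compact $S\subset\C$.
\item[(b)] $(1-|\lambda|)^2\gamma(K)\lesssim\gamma(L_\lambda(K))\lesssim(1-|\lambda|)^{-1}\gamma(K)$.
\item[(c)] $\gamma(\{|\cC g|\ge a\})\lesssim\|g\|/a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $\mu_0$ in class (ii) with $\mu_0(K)\gtrsim\gamma(K)$. Let $\mu$ be its restriction to the set of $x$ with $\iint c(x,y,z)^2\,d\mu_0(y)\,d\mu_0(z)\le2$. By Chebyshev's inequality $\mu(K)\ge\mu_0(K)/2$. For compact $S$ we have $c^2(\mu|_S)\le2\mu(S)$, so $\frac12\mu|_S$ is in class (ii) for $S$.

(b) Let $L$ be a linear map with singular values $s_1\ge s_2>0$, and put $t=s_2^2/s_1$. Then $c(Lx,Ly,Lz)\le t^{-1}c(x,y,z)$, and the preimage of a disc of radius $r$ lies in a disc of radius $r/s_2$. So if $\mu$ is in class (ii) for $K$, then $t$ times the image of $\mu$ under $L$ is in class (ii) for $L(K)$. Hence $\gamma(L(K))\gtrsim t\gamma(K)$. Apply this to $L_\lambda$ and to $L_\lambda^{-1}$.

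(c) The set in question is covered by the four compact sets $K_j=\{\operatorname{Re}(i^j\cC g)\ge a/2\}$. If $\mu$ is in class (i) for $K_j$, then
\[
\tfrac a2\,\mu(K_j)\le\Big|\int\cC g\,d\mu\Big|=\Big|\int g\,\cC\mu\Big|\le\|g\| .
\]
Now use the last statement of Theorem \ref{t:tolsa}.
\end{proof}

\subsection{Complex directions}
For $g\in C_c^\infty(\C)$, $x\in\C$ and $\lambda\in\D$, set
\[
F_g(x,\lambda)=\int\frac{g(y)}{L_\lambda(x-y)}\,dy .
\]
Thus $F_g(x,0)=\cC g(x)$. More generally,
\begin{equation}\label{shear}
F_g(x,\lambda)=\cC g^\lambda(L_\lambda x),\qquad\text{where } g^\lambda=\frac{g\circ L_\lambda^{-1}}{\det L_\lambda}\text{ and }\|g^\lambda\|=\|g\| .
\end{equation}

The next lemma links analytic capacity to projections. Let $R_\theta g(t)$ be the integral of $g$ over the line $\pi_\theta^{-1}\{t\}$. Let $Hh(t)=\pi^{-1}\,\mathrm{p.v.}\!\int h(t-u)\,du/u$ be the Hilbert transform. Define a Borel function on lines by
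\[
\Lambda_g(\pi_\theta^{-1}\{t\})=\frac\pi2\Big(|HR_\theta g(t)|+R_\theta|g|(t)\Big).
\]

\begin{lemma}\label{l:F}
Let $g\in C_c^\infty(\C)$ and $x\in\C$. The function $\lambda\mapsto F_g(x,\lambda)$ is analytic in $\D$ and extends continuously to $\overline\D$. Moreover,
\begin{align}
\int_0^\pi|F_g(x,e^{2i\theta})|^{1/2}\,d\theta&\lesssim\Big(\int\frac{|g(y)|}{|x-y|}\,dy\Big)^{1/2},\label{hardy}\\
|F_g(x,e^{2i\theta})|&\le\Lambda_g(\ell_{x,\theta}),\qquad\theta\in[0,\pi),\label{bdry}\\
\eta(\{\Lambda_g>a\})&\lesssim\|g\|/a,\qquad a>0.\label{weak}
\end{align}
\end{lemma}

\begin{proof}
In polar coordinates $y=x-re^{i\varphi}$ we have
\[
F_g(x,\lambda)=\int_0^{2\pi}\frac{e^{-i\varphi}\,G(\varphi)}{1+\lambda e^{-2i\varphi}}\,d\varphi,
\qquad G(\varphi)=\int_0^\infty g(x-re^{i\varphi})\,dr .
\]
So $F_g(x,\cdot)$ is analytic, and its Taylor coefficients are, up to constant factors, Fourier coefficients of the smooth function $G$. They decay rapidly, which gives the continuous extension. The same formula exhibits $F_g(x,\cdot)$ as the Cauchy integral of a complex measure on $\T$ with total variation at most
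\[
\int_0^{2\pi}|G(\varphi)|\,d\varphi\le\int\frac{|g(y)|}{|x-y|}\,dy .
\]
The Cauchy integral maps measures boundedly into the Hardy space $H^{1/2}$ (see \cite[Theorems 3.5 and 4.2]{Dur}). This is \eqref{hardy}.

Next, let $\lambda=re^{2i\theta}$ and write $x-y=e^{i\theta}(t+is)$, so that $t=\pi_\theta(x-y)$. Then $L_\lambda(x-y)=(1+r)e^{i\theta}(t+i\beta s)$, where $\beta=(1-r)/(1+r)$. Hence
\[
F_g(x,re^{2i\theta})=\frac{e^{-i\theta}}{1+r}\int_\R\int_\R\frac{g(x-e^{i\theta}(t+is))}{t+i\beta s}\,dt\,ds .
\]
Since $g\in C_c^\infty$, the inner integral is bounded uniformly in $\beta>0$ and $s\ne0$, and it vanishes for large $|s|$. Let $r\to1$. The Plemelj formula and dominated convergence give
\[
F_g(x,e^{2i\theta})=\frac{\pi e^{-i\theta}}2\Big(HR_\theta g(\pi_\theta(x))-i\int_\R\operatorname{sign}(s)\,g(x-ise^{i\theta})\,ds\Big).
\]
The last integral is taken along $\ell_{x,\theta}$, so \eqref{bdry} follows.

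Finally, $R_\theta g$ and $R_\theta|g|$ have $L^1$ norm at most $\|g\|$ for each $\theta$. So \eqref{weak} follows from the weak $(1,1)$ inequality for $H$ and Chebyshev's inequality, after integrating in $\theta$.
\end{proof}

\section{Proof of Theorem \ref{main} in two main steps}\label{s:main}

Let $\varepsilon>0$. We call a compact set $E$ \emph{$\varepsilon$-thin} if for every $\kappa>0$ there are finitely many non-empty compact sets $X_j$ and radii $\delta_j\in(0,1/e]$ such that
\begin{equation}\label{thin}
E\subset\bigcup_jX_j\quad\text{and}\quad\sum_j\gamma(X_j(\delta_j))\,(\log1/\delta_j)^{\varepsilon}<\kappa .
\end{equation}

\subsection{Step 1. From removability to coverings}
The first step replaces the hypothesis of Theorem \ref{main} by one which involves only the ordinary capacity $\gamma$. The gain is that thinness is preserved by invertible linear maps.

\begin{proposition}\label{prop1}
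If $E$ and $\varepsilon$ satisfy the hypothesis of Theorem \ref{main}, then $E$ is $(\varepsilon/2)$-thin.
\end{proposition}

\subsection{Step 2. From coverings to lines}
The second step is the core of the paper.

\begin{proposition}\label{prop2}
If $E$ is $\varepsilon$-thin for some $\varepsilon>0$, then there is a Borel set of lines $\cZ$ with $\eta(\cZ)=0$ such that \eqref{concl} holds for every $x\in E$.
\end{proposition}

Theorem \ref{main} is the combination of the two propositions.

\begin{proof}[Proof of Corollary \ref{cor1}]
Suppose that a set $\cZ$ as in Proposition \ref{prop2} exists for $E=\spt\mu$. Put $Z_\theta=\{t:\pi_\theta^{-1}\{t\}\in\cZ\}$. For almost every $\theta$ the set $Z_\theta$ is Lebesgue null, since $\eta(\cZ)=0$. By \eqref{concl} and Fubini's theorem, $Z_\theta$ carries $\pi_\theta\mu$ for almost every $\theta$. This contradicts the hypothesis on $\mu$, so no such $\cZ$ exists.

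The first claim now follows from Theorem \ref{main}. If \eqref{decay} failed for some $\varepsilon$, then $\gamma(E(\delta))(\log1/\delta)^{\varepsilon/2}$ would tend to zero along a sequence $\delta\to0$. Then $E$ would be $(\varepsilon/2)$-thin, with coverings consisting of the single set $E$, and Proposition \ref{prop2} would produce $\cZ$.
\end{proof}

\section{Proof of Proposition \ref{prop1}}\label{s:prop1}

We need a version of Lemma \ref{l:cap}(c) for neighbourhoods of level sets. With Section \ref{s:endpoint} in mind, we prove it for all $\lambda$ at once. Define
\[
A_g(x)=\sup_{\lambda\in\D}\,(1-|\lambda|)^8\,|F_g(x,\lambda)| .
\]
Clearly $A_g\ge|\cC g|$. Since $|L_\lambda z|\ge(1-|\lambda|)|z|$, we have $|\nabla_xF_g(x,\lambda)|\lesssim_g(1-|\lambda|)^{-1}$. So $A_g$ is continuous.

\begin{lemma}\label{l:level}
Let $X\subset\C$ be compact, and let $a,\delta>0$. If $g\in C_c^\infty(\C)$ vanishes on $X(\delta)$ and $A_g\ge a$ on $X$, then $\gamma(X(\delta))\lesssim\|g\|/a$.
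\end{lemma}

\begin{proof}
Let $x\in X$. The function $|F_g(x,\cdot)|^{1/2}$ is subharmonic. Its mean value inequality on the discs $B(\lambda,(1-|\lambda|)/2)$ gives
\begin{equation}\label{mean1}
a^{1/2}\le A_g(x)^{1/2}\lesssim\int_\D(1-|\lambda|)^2\,|F_g(x,\lambda)|^{1/2}\,d\lambda .
\end{equation}
Fix $\lambda\in\D$. The function $g^\lambda$ from \eqref{shear} vanishes on the disc $B(L_\lambda x,(1-|\lambda|)\delta)$, so $|\cC g^\lambda|^{1/2}$ is subharmonic in its interior. The preimage of this disc under $L_\lambda$ is an ellipse contained in $B(x,\delta)$, with area at least $(1-|\lambda|)\delta^2$. Therefore
\begin{equation}\label{mean2}
|F_g(x,\lambda)|^{1/2}\le\frac1{(1-|\lambda|)\delta^2}\int_{B(x,\delta)}|F_g(y,\lambda)|^{1/2}\,dy .
\end{equation}
For each $x_0\in X(\delta)$ there is $x\in X$ with $B(x,\delta)\subset B(x_0,2\delta)$. So \eqref{mean1} and \eqref{mean2} imply
\begin{equation}\label{mean3}
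a^{1/2}\lesssim\int_\D\frac{1-|\lambda|}{\delta^2}\int_{B(0,2\delta)}|F_g(x_0+h,\lambda)|^{1/2}\,dh\,d\lambda,\qquad x_0\in X(\delta).
\end{equation}

Let $\mu$ be the measure given by Lemma \ref{l:cap}(a) for $K=X(\delta)$. By \eqref{shear} and Lemma \ref{l:cap}(b),(c), for all $h$, $\lambda$ and $t>0$ we have
\[
\mu(\{x_0:|F_g(x_0+h,\lambda)|\ge t\})\lesssim\gamma\big(L_\lambda^{-1}\{|\cC g^\lambda|\ge t\}\big)\lesssim\frac{\|g\|}{(1-|\lambda|)^2\,t}.
\]
By \eqref{kolm},
\[
\int|F_g(x_0+h,\lambda)|^{1/2}\,d\mu(x_0)\lesssim\frac{(\|g\|\,\mu(K))^{1/2}}{1-|\lambda|}.
\]
Integrating \eqref{mean3} against $\mu$ now gives $a^{1/2}\mu(K)\lesssim(\|g\|\,\mu(K))^{1/2}$. Hence $\gamma(K)\lesssim\mu(K)\lesssim\|g\|/a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
Let $w$ be the right hand side of \eqref{growth}. By hypothesis $\gamma_w(E)=0$. Given $\kappa>0$, Lemma \ref{l:dual} provides $g\in C_c^\infty(\C\setminus E)$ with $\cC g=1$ on $E$ and $\int w|g|\le\kappa$.

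For $j\ge0$ let $\delta_j=\exp(-2^j)$. The open sets
\[
U_0=\{\dist(\cdot,E)>\delta_0\},\qquad U_j=\{\delta_j<\dist(\cdot,E)<2\delta_{j-1}\},\quad j\ge1,
\]
cover $\C\setminus E$, and $w\gtrsim_\varepsilon2^{j\varepsilon}$ on $U_j$. Using a partition of unity, write $g$ as a finite sum $\sum_jg_j$ with $g_j\in C_c^\infty(U_j)$ and $\sum_j|g_j|=|g|$. Note that $g_j$ vanishes on $E(\delta_j)$.

Let $c=(\sum_{j\ge0}2^{-j\varepsilon/2})^{-1}$ and
\[
X_j=\{x\in E:|\cC g_j(x)|\ge c\,2^{-j\varepsilon/2}\}.
\]
These compact sets cover $E$, because $\sum_j\cC g_j=1$ on $E$. We discard the empty ones. By Lemma \ref{l:level},
\[
\sum_j\gamma(X_j(\delta_j))\,(\log1/\delta_j)^{\varepsilon/2}\lesssim_\varepsilon\sum_j2^{j\varepsilon}\|g_j\|\lesssim_\varepsilon\int w|g|\le\kappa .
\]
Since $\kappa$ is arbitrary, $E$ is $(\varepsilon/2)$-thin.
\end{proof}

\section{Proof of Proposition \ref{prop2}}\label{s:prop2}

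\subsection{Sketch of the proof}
Duality gives a function $g$ of very small norm with $F_g(x,\lambda)=1$ at a prescribed point $\lambda\in\D$. By \eqref{bdry} and \eqref{weak}, the boundary values of $F_g(x,\cdot)$ are small in all directions $\theta$ for which $\ell_{x,\theta}$ avoids a small set of lines. In the remaining directions they are, in the sense of \eqref{hardy}, at most about $\log(1/\delta)$. If the directions of the first kind carry almost all of the harmonic measure seen from $\lambda$, this contradicts Jensen's inequality. Any set of directions with positive measure is seen in this way from some $\lambda$. This freedom to move $\lambda$ is what allows every $\varepsilon>0$.

\subsection{The null set}
For each $k\ge1$, fix sets $X_{k,j}$ and radii $\delta_{k,j}$ satisfying \eqref{thin} with $\kappa=4^{-k}$, and write $N_{k,j}=\log(1/\delta_{k,j})\ge1$. Fix also a countable dense set $\mathcal D\subset\D$.

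Let $\lambda\in\mathcal D$. Apply Lemma \ref{l:dual} with $w=1$ to the set $L_\lambda(X_{k,j}(\delta_{k,j}))$, which has positive capacity, and pull the resulting function back by \eqref{shear}. We obtain $g=g_{\lambda,k,j}\in C_c^\infty(\C)$ such that
\begin{equation}\label{gprop}
g=0\text{ on }X_{k,j}(\delta_{k,j}),\qquad F_g(x,\lambda)=1\text{ for }x\in X_{k,j},
\end{equation}
and $\|g\|\le2\gamma(L_\lambda(X_{k,j}(\delta_{k,j})))$. By Lemma \ref{l:cap}(b) and \eqref{thin},
\begin{equation}\label{gsum}
\sum_j\|g_{\lambda,k,j}\|\,N_{k,j}^\varepsilon\lesssim_\lambda4^{-k}.
\end{equation}

For any $g$, consider the open set
\[
V_g=\Big\{x\in\C:\int_{B(x,r)}|g|>r\text{ for some }r>0\Big\}.
\]
By the $5r$ covering theorem, $V_g$ is covered by discs whose radii sum to at most $5\|g\|$. So $\eta(\cL(V_g))\lesssim\|g\|$. Define
\[
\cZ_{\lambda,k}=\bigcup_j\Big(\big\{\Lambda_{g_{\lambda,k,j}}>2^{-k}N_{k,j}^{-\varepsilon}\big\}\cup\cL(V_{g_{\lambda,k,j}})\Big).
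\]
By \eqref{weak} and \eqref{gsum}, $\eta(\cZ_{\lambda,k})\lesssim_\lambda2^{-k}$. The Borel--Cantelli lemma shows that
\[
\cZ=\bigcup_{\lambda\in\mathcal D}\ \bigcap_{m\ge1}\ \bigcup_{k\ge m}\cZ_{\lambda,k}
\]
is a Borel set with $\eta(\cZ)=0$.

\subsection{Proof of \eqref{concl}}
Fix $x\in E$, and assume to the contrary that
\[
G=\{e^{2i\theta}:\ell_{x,\theta}\notin\cZ\}\subset\T
\]
has positive measure. Put $\beta=\varepsilon/(1+\varepsilon)$, and let $\omega_\lambda$ be the harmonic measure of $\D$ with pole at $\lambda$. The function $\lambda\mapsto\omega_\lambda(G)$ is continuous, and by Fatou's theorem it has radial limit $1$ at almost every point of $G$. So we can fix $\lambda\in\mathcal D$ with $\omega_\lambda(G)>1-\beta$.

Let $G_k=\{e^{2i\theta}:\ell_{x,\theta}\notin\cZ_{\lambda,k}\}$. Every point of $G$ belongs to $G_k$ for all large $k$. By Fatou's lemma,
\begin{equation}\label{Gk}
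\omega_\lambda(G_k)>1-\beta\qquad\text{for all large }k.
\end{equation}
Take such a $k$, and choose $j$ with $x\in X_{k,j}$. Abbreviate
\[
g=g_{\lambda,k,j},\qquad\delta=\delta_{k,j},\qquad N=N_{k,j},\qquad f=F_g(x,\cdot).
\]
By \eqref{gprop}, \eqref{bdry} and the definition of $G_k$,
\begin{equation}\label{small}
f(\lambda)=1\quad\text{and}\quad|f|\le2^{-k}N^{-\varepsilon}\text{ on }G_k .
\end{equation}

We next bound $f$ on the rest of the circle. Since $G_k\ne\emptyset$, some line through $x$ misses $V_g$, and thus $x\notin V_g$. Also $g=0$ on $B(x,\delta)$. Summing over the dyadic annuli with radii between $\delta$ and $1$, and using \eqref{gsum} for the region $|x-y|>1$, we get
\[
\int\frac{|g(y)|}{|x-y|}\,dy\lesssim N+\|g\|\lesssim_\lambda N .
\]
The density of $\omega_\lambda$ is bounded, so \eqref{hardy} yields $\int|f|^{1/2}\,d\omega_\lambda\lesssim_\lambda N^{1/2}$. We use this together with the elementary inequality $\log|f|\le\log N+2(|f|/N)^{1/2}$. By \eqref{Gk},
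\begin{equation}\label{large}
\int_{\T\setminus G_k}\log|f|\,d\omega_\lambda\le\beta\log N+C_\lambda,
\end{equation}
where $C_\lambda$ depends only on $\lambda$.

The function $f$ is analytic in $\D$ and continuous on $\overline\D$. Jensen's inequality, combined with \eqref{Gk}, \eqref{small} and \eqref{large}, gives
\begin{align*}
0=\log|f(\lambda)|\le\int_\T\log|f|\,d\omega_\lambda
&\le-(1-\beta)(k\log2+\varepsilon\log N)+\beta\log N+C_\lambda\\
&=-(1-\beta)\,k\log2+C_\lambda ,
\end{align*}
because $(1-\beta)\varepsilon=\beta$. This is false for large $k$. Hence $G$ is a null set, which proves Proposition \ref{prop2}. \qed

\section{The endpoint $\varepsilon=0$}\label{s:endpoint}

If we only know that $\gamma(E)=0$, there is no gain to offset the term $\beta\log N$ in \eqref{large}. We will instead control $F_g(x,\cdot)$ inside the disc, with a bound independent of $\delta$, and apply Jensen's inequality in a smaller domain.

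\subsection{Functions of controlled growth}

\begin{lemma}\label{l:iter}
There is an absolute constant $a_0\ge1$ with the following property. For every non-empty compact $E\subset\C$ and every $\delta>0$, there are $g_1,\dots,g_m\in C_c^\infty(\C)$ such that
\[
\sum_n\|g_n\|\le4\gamma(E(\delta)),
\]
and for every $x\in E$ there is $n$ with $F_{g_n}(x,0)=1$ and $A_{g_n}(x)\le a_0$.
\end{lemma}

\begin{proof}
Let $X_1=E$. Suppose that a non-empty compact set $X_n$ has been defined. By Lemma \ref{l:dual} there is $g_n$ vanishing on $X_n(\delta)$, with $\cC g_n=1$ on $X_n$ and $\|g_n\|\le2\gamma(X_n(\delta))$. Set
\[
X_{n+1}=\{x\in X_n:A_{g_n}(x)\ge a_0\}.
\]
This set is compact. If $a_0$ is large enough, Lemma \ref{l:level} gives
\[
\gamma(X_{n+1}(\delta))\le\tfrac12\gamma(X_n(\delta)).
\]
On the other hand, $\gamma(X(\delta))\ge\delta$ for every non-empty $X$. So $X_{m+1}=\emptyset$ for some $m$. The norms $\|g_n\|$ are dominated by a geometric series with sum $4\gamma(E(\delta))$, and every $x\in E$ lies in some $X_n\setminus X_{n+1}$.
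\end{proof}

\subsection{Proof of Theorem \ref{endpoint}}
Choose $\delta_k>0$ with $\gamma(E(\delta_k))\le4^{-k}$, and let $g_{k,n}$ be the functions given by Lemma \ref{l:iter} for $\delta=\delta_k$. Define
\[
\Lambda=\sup_{k,n}\,2^k\Lambda_{g_{k,n}} .
\]
By \eqref{weak}, $\eta(\{\Lambda>t\})\lesssim t^{-1}\sum_{k,n}2^k\|g_{k,n}\|\lesssim t^{-1}$.

Fix $x\in E$. For each $k$, Lemma \ref{l:iter} and \eqref{bdry} provide a function $f_k=F_{g_{k,n}}(x,\cdot)$, analytic in $\D$ and continuous on $\overline\D$, such that
\begin{equation}\label{fk}
f_k(0)=1,\qquad|f_k(\lambda)|\le\frac{a_0}{(1-|\lambda|)^{8}},\qquad|f_k(e^{2i\theta})|\le2^{-k}\Lambda(\ell_{x,\theta}).
\end{equation}

Let $K$ be a set of finite entropy and positive measure, viewed as a subset of $\T$. After adding finitely many points to $K$, we may assume that its complementary arcs $I$ have length at most $1$. Let $\Omega$ be the interior of the convex hull of $K$. Then $B(0,\frac12)\subset\Omega$, and $\partial\Omega$ is the union of $K$ and the chords $c_I$ spanned by the arcs $I$.

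Let $\omega$ be the harmonic measure of $\Omega$ with pole at $0$. We claim that
\begin{equation}\label{harm}
\omega\lesssim\mathcal H^1|_{\partial\Omega}\quad\text{and}\quad\omega(K)>0 .
\end{equation}
Indeed, let $\phi\colon\D\to\Omega$ be a conformal map with $\phi(0)=0$. As $\partial\Omega$ is rectifiable, $\phi'\in H^1$, and arc length on $\partial\Omega$ is the image of $|\phi'(\zeta)|\,|d\zeta|$ under $\phi$ \cite[Chapter 3]{Dur}. This gives $\omega(K)>0$. The distortion theorem for convex maps \cite[Theorem 2.15]{Dur2} gives $|\phi'|\ge|\phi'(0)|/4\ge1/8$, and the first claim follows.

If $\lambda\in c_I$ has distances $s$ and $s'$ to the endpoints of $c_I$, then $1-|\lambda|^2=ss'$. So by \eqref{harm},
\[
\sum_I\int_{c_I}\log\frac1{1-|\lambda|}\,d\omega(\lambda)\lesssim\sum_I|I|\log\frac e{|I|}<\infty .
\]
Now apply Jensen's inequality to $f_k$ in $\Omega$. On the chords we use the second bound in \eqref{fk}, and on $K$ we use the third bound together with \eqref{harm}. The result is
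\[
0\le\int_{\partial\Omega}\log|f_k|\,d\omega\le-\omega(K)\,k\log2+C\int_K\log\big(1+\Lambda(\ell_{x,\theta})\big)\,d\theta+C_K,
\]
where $C$ is absolute and $C_K<\infty$ depends only on $K$. Letting $k\to\infty$, we see that the integral over $K$ is infinite. \qed

\subsection{Proof of Corollary \ref{cor2}}
Suppose that $\gamma(E)=0$, and let $\Lambda$ be given by Theorem \ref{endpoint}. Abbreviate $\rho=\rho_\theta(\pi_\theta(x))$. The restriction of $\pi_\theta\mu$ to $\{\rho_\theta<\infty\}$ is the measure $\rho_\theta(t)\,dt$. Hence, by \eqref{kolm},
\[
\int\int_0^\pi\mathbf 1_{\{\rho<\infty\}}\,\frac{\Lambda(\ell_{x,\theta})^{1/2}}{1+\rho}\,d\theta\,d\mu(x)\le\int_{\cL(E)}\Lambda^{1/2}\,d\eta<\infty .
\]
So we can choose $x\in E$ for which the inner integral is finite and $K_x$ exists. Then $\rho<\infty$ for almost every $\theta\in K_x$, and for these $\theta$,
\[
\log(1+\Lambda)\le2\log(1+\Lambda^{1/2})\le2\log(1+\rho)+\frac{2\Lambda^{1/2}}{1+\rho}.
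\]
The right hand side is integrable over $K_x$. This contradicts Theorem \ref{endpoint}. \qed

\section{The Nikodym example}\label{s:nikodym}

If $\mathcal H^1(E)<\infty$, then the conclusion of Theorem \ref{main} implies $\Fav(E)=0$. Indeed, for $\mu=\mathcal H^1|_E$ the measure $\pi_\theta\mu$ dominates Lebesgue measure on $\pi_\theta(E)$, and $\pi_\theta\mu$ is singular for almost every $\theta$ by the proof of Corollary \ref{cor1}. For general compact sets this implication fails. The example is the dual of a Nikodym set.

\begin{proposition}\label{p:nik}
There are a compact set $E\subset\C$ with $\Fav(E)>0$ and a Borel set of lines $\cZ$ with $\eta(\cZ)=0$ such that \eqref{concl} holds for every $x\in E$.
\end{proposition}

\begin{proof}
There is a Borel set $Z\subset\R^2$ of zero area such that every $p\in\R^2$ lies on a line contained in $Z\cup\{p\}$, see \cite{Fal}. By Fubini's theorem, this line is non-vertical for almost every $p$.

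To $p=(a,b)$ we associate the line $\ell_p=\{x:x_1+ax_2=b\}$. This correspondence preserves null sets in both directions. The lines $\ell_p$ through a given point $x$ correspond to the points $p$ of the non-vertical line $x^*=\{(a,x_1+ax_2):a\in\R\}$, and every non-vertical line has the form $x^*$.

The set of pairs $(p,x)$ with $p\in x^*$ and $\mathcal H^1(x^*\setminus Z)=0$ is Borel, and almost every $p$ occurs in such a pair. By the Jankov--von Neumann selection theorem and Lusin's theorem, there are a compact set $P$ of positive area and a continuous map $p\mapsto x(p)$ on $P$ such that $(p,x(p))$ is such a pair for all $p\in P$.

Let $E=\{x(p):p\in P\}$ and $\cZ=\{\ell_p:p\in Z\}$. Then $\eta(\cZ)=0$, and \eqref{concl} holds for every $x\in E$. Every line $\ell_p$ with $p\in P$ meets $E$, so $\Fav(E)>0$.
\end{proof}

Every measure on this set has singular projections in almost every direction. Thus a proof of \eqref{conj} has to deal with sets to which neither Corollaries \ref{cor1} and \ref{cor2} nor the criterion of \cite{CT} apply.

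\end{document}
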